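\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Expansive flows on manifolds of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D20, 37C10, 57R25}
\keywords{Expansive Flow, Measure-Expansive Flow, Quasi-Anosov Flow}

\begin{document}

\begin{abstract}
We prove that every nonsingular vector field on a closed manifold of dimension at least $25$ is homotopic to a smooth quasi-Anosov one, whose flow is therefore robustly expansive. As an application, such a manifold carries an expansive flow, or a measure-expansive flow, if and only if its Euler characteristic vanishes. In particular, the spheres $S^n$ with $n\geq25$ odd carry expansive flows.
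\end{abstract}

\maketitle

\section{Introduction}

\noindent
A basic problem about the {\em expansive flows} of Bowen and Walters \cite{bw} is to decide which closed manifolds carry them. Such flows have no singularities, so the Euler characteristic must vanish. In low dimensions this is far from sufficient. No closed surface carries an expansive flow \cite{hs}, and Carrasco-Olivera and Morales \cite{cm} studied the same obstruction for their wider class of {\em measure-expansive flows}. In dimension three, expansive flows were described by Inaba and Matsumoto \cite{im} and by Paternain \cite{p}, who proved that the fundamental group must grow exponentially. In particular $S^3$ carries none, although Artigue \cite{a} found a flow on $S^3$ with singularities which is expansive in the weaker sense of Komuro.

In higher dimensions the classical examples are Anosov flows, expansive geodesic flows, suspensions of expansive homeomorphisms, and the {\em quasi-Anosov} systems of Franks and Robinson \cite{fr}, \cite{r}. The quasi-Anosov condition characterizes $C^1$ robust expansivity, by Ma\~n\'e \cite{ma} for diffeomorphisms and by Moriyasu, Sakai and Sun \cite{mss} for flows. We know of no earlier example of an expansive flow on a closed simply connected manifold.

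Here we solve the existence problem in all dimensions $n\geq 25$: the Euler characteristic is the only obstruction. In fact, robustly expansive flows exist in every homotopy class of nonsingular vector fields. The closest earlier statement is Asimov's theorem \cite{as} that in dimension at least four every such class contains a Morse--Smale field.

As in \cite{fr} and \cite{r}, our flows have finitely many hyperbolic pieces, and the stable dimension drops along the orbits joining them. This is opposite to what happens for a gradient. We reverse the order by replacing the critical points of a Morse function with solenoidal hyperbolic sets of prescribed stable dimension. The Morse function is adapted to the eigenvalue crossings of a generic field of symmetric operators. This removes the homotopical obstruction to separating stable and unstable directions, and convex integration then separates them.

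Several ingredients come from elsewhere. Solenoids over tori were realized in Euclidean spaces with small codimension by Ding, Liu, Wang and Yao \cite{dlwy}. That cancelling two saddles with extra connections creates a horseshoe goes back to Shilnikov \cite{sh}. Our use of positive matrices is inspired by the theory of flow equivalence \cite{f}, and our use of quadratic forms follows Lewowicz \cite{l}. Convex integration is due to Gromov \cite{g}; it was carried out with shears by M\"uller and \v{S}ver\'ak \cite{ms}.

\section{Statement of the results}

\noindent
Throughout, $M$ is a closed connected smooth manifold of dimension $n$, with a Riemannian distance $d$. For a continuous flow $\phi$ on $M$ and $\delta>0$, let $\Gamma_\delta(x)$ be the set of points $y$ admitting a continuous $h:\R\to\R$ with $h(0)=0$ and $d(\phi_t(x),\phi_{h(t)}(y))\leq\delta$ for all $t$. The following notions are taken from \cite{bw} and \cite{cm}.

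\begin{definition}
The flow $\phi$ is {\em expansive} if to each $\epsilon>0$ there corresponds $\delta>0$ with $\Gamma_\delta(x)\subset\phi_{(-\epsilon,\epsilon)}(x)$ for all $x$. A Borel measure is {\em expansive} for $\phi$ if, for some $\delta>0$, it vanishes on all Borel subsets of all the sets $\Gamma_\delta(x)$. The flow is {\em measure-expansive} if each Borel measure giving zero mass to every orbit is expansive.
\end{definition}

For a nonsingular $C^1$ vector field $X$, the derivative of the flow induces the {\em linear Poincar\'e flow} $P_t$ on the normal bundle $\nu_X=TM/\R X$.

\begin{definition}
A nonsingular vector field $X$ is {\em quasi-Anosov} if $\sup_{t\in\R}|P_tv|=\infty$ for every nonzero $v\in\nu_X$.
\end{definition}

Our main result is the following.

\begin{thm}
\label{main}
If $n\geq25$, then every nonsingular vector field on $M$ is homotopic, through nonsingular vector fields, to a $C^\infty$ quasi-Anosov vector field.
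\end{thm}

Nothing is assumed about the orientability, the fundamental group or the tangent bundle of $M$. This allows us to answer the existence problem.

\begin{thm}
\label{exist}
If $n\geq 25$, the following properties are equivalent:
\begin{enumerate}
\item[(B1)] $\chi(M)=0$.
\item[(B2)] There is a nonempty $C^1$ open set of vector fields on $M$ whose flows are expansive.
\item[(B3)] $M$ carries a continuous expansive flow.
\item[(B4)] $M$ carries a continuous measure-expansive flow.
\end{enumerate}
\end{thm}

Property (B1) holds whenever $n$ is odd. It also holds for $N\times S^3\times S^{n-7}$, where $N$ is any closed $4$-manifold. So we obtain the following contrast with Paternain's theorem.

\begin{cor}
Every closed manifold of odd dimension $n\geq25$, and in particular $S^n$, carries a smooth expansive flow. For each $n\geq25$, every finitely presented group is the fundamental group of a closed $n$-manifold with a smooth expansive flow.
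\end{cor}

\begin{rmk}
Both theorems fail for $n=2,3$. The bound $25$ comes from a count in the proof, and we leave the range $4\leq n\leq24$ open. The flows we construct are neither transitive nor Anosov.
\end{rmk}

\section{Preliminaries}

\noindent
We put $m=n-1$ and write $D^j$ for the closed unit disc of $\R^j$. Vector fields are smooth unless stated otherwise. A compact invariant set $\Lambda$ without zeros is {\em hyperbolic} if $\nu_X|_\Lambda=E^-\oplus E^+$, where $E^-$ is exponentially contracted and $E^+$ exponentially expanded by $P_t$. Its {\em stable dimension} is the rank of $E^-$. For large $T$ the quadratic form
\begin{equation}
\label{lyap}
B(v)=\int_0^T\left(|P_tv|^2-|P_{-t}v|^2\right)dt
\end{equation}
is negative on $E^-$ and positive on $E^+$, and its derivative along $P_t$ is positive definite near $\Lambda$.

The first lemma is contained in \cite{mss}. We recall the short argument.

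\begin{lemma}
\label{robust}
Every vector field sufficiently $C^1$ close to a quasi-Anosov one has an expansive flow.
\end{lemma}

\begin{proof}
By compactness there is $T$ such that each $v\neq0$ satisfies $|P_tv|>3|v|$ for some $|t|\leq T$. This property is $C^1$ open, so it suffices to show that it implies expansivity.

Let $y\in\Gamma_\delta(x)$, with $\delta$ small. A short orbit arc joins $\phi_{h(t)}(y)$ to a point $\exp v(t)$, where $v(t)$ is orthogonal to $X(\phi_t(x))$ and $|v(t)|=O(\delta)$. As $h$ is continuous, these points correspond under holonomy. Hence $|v(t+t')-P_{t'}v(t)|\leq|v(t)|$ for $|t'|\leq T$. This gives $\sup|v|\geq2\sup|v|$, so $v\equiv0$ and $y=\phi_r(x)$ with $|r|=O(\delta)$.
\end{proof}

Next we show that two families of subspaces can be separated by an isotopy as soon as they can be separated linearly. We use the loop lemma of convex integration (\cite{g}, Section 2.4; see also \cite{mdn}) in the following form. {\em Let $\Omega\subset\R^m\times\R^{m-1}$ be open and let $\beta$ be a smooth compactly supported section of $\Omega$. Suppose that each fiber $\Omega_z$ is connected and has $0$ in its convex hull. Then there is a smooth family of loops $\gamma(z,\cdot):\R/\Z\to\Omega_z$ with mean zero, vanishing for $z$ outside a compact set.}

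\begin{lemma}
\label{shear}
Let $\Sigma$ be a closed $m$-manifold. Let $\mathcal U,\mathcal S\subset T\Sigma$ be closed sets whose fibers are linear subspaces of dimensions at most $u$ and $m-1-u$ respectively. Suppose that $A\mathcal U\cap\mathcal S=0$ for a bundle automorphism $A$ of $T\Sigma$ homotopic to the identity. Then $Dh(\mathcal U)\cap\mathcal S=0$ for some diffeomorphism $h$ isotopic to the identity.
\end{lemma}

\begin{proof}
Write $A$ as a product of automorphisms close to the identity and supported in charts. The Lie algebra $\mathfrak{sl}_m$ has a basis of matrices $v_i\otimes\ell_i$ with $\ell_i(v_i)=0$. By the inverse function theorem, every matrix near $I$ is a positive multiple of $\prod_i(I+\alpha_iv_i\otimes\ell_i)$, where the $\alpha_i$ are smooth functions vanishing at $I$. Scalars do not move subspaces. So we can assume that $A$ is a product of {\em shears}, each of the form $I+\beta(z)\otimes dz_m$ in some chart $\R^m$, with $\beta$ compactly supported and taking values in $\ker dz_m=\R^{m-1}$.

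It suffices to treat one shear. Indeed, if $A=A'A_1$ with $A_1$ a shear, that case gives $h_1$ with $Dh_1(\mathcal U)\cap A'^{-1}\mathcal S=0$, and we continue with $A'$ and $Dh_1(\mathcal U)$.

For one shear, consider the open set
$$
\Omega=\{(z,v)\in\R^m\times\R^{m-1}:(I+v\otimes dz_m)\,\mathcal U_z\cap\mathcal S_z=0\},
$$
of which $\beta$ is a section. Put $U_0=\mathcal U_z\cap\ker dz_m$. All the shears fix $U_0$, so $U_0\cap\mathcal S_z=0$. If $U_0=\mathcal U_z$, then $\Omega_z=\R^{m-1}$. Otherwise take $w\in\mathcal U_z$ with $dz_m(w)=1$. Then $v\notin\Omega_z$ exactly when $w+v\in U_0+\mathcal S_z$, a subspace of dimension at most $m-2$. So the complement of $\Omega_z$ is empty or is an affine subspace of codimension at least two, and the loop lemma applies. Define
$$
h(z)=z+\epsilon\int_0^{z_m/\epsilon}\gamma(z,\theta)\,d\theta .
$$
This map preserves each hyperplane $z_m=\mathrm{const}$, and on each of them it is a compactly supported $C^1$ small perturbation of the identity. Hence it is a diffeomorphism isotopic to the identity. Moreover,
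$$
h(z)=z+O(\epsilon),\qquad Dh(z)=I+\gamma(z,z_m/\epsilon)\otimes dz_m+O(\epsilon).
$$
Since $\mathcal U$ and $\mathcal S$ are closed, compactness gives the result for small $\epsilon$.
\end{proof}

It follows that the quasi-Anosov property can be tested on an auxiliary linear flow.

\begin{lemma}
\label{formal}
Let $X$ be a nonsingular field on $M$ with finitely many hyperbolic sets $\Lambda_s$, where $\Lambda_s$ has stable dimension $s$. Let $f$ be a smooth function with $f=s$ on $\Lambda_s$ and $Xf<0$ outside $\Lambda=\bigcup\Lambda_s$. Suppose that some linear flow $\Psi$ on $\nu_X$, covering the flow of $X$, has the same generator as $P$ near $\Lambda$ and has no nonzero bounded orbit. Then $X$ is homotopic to a quasi-Anosov field.
\end{lemma}

\begin{proof}
The vectors with bounded forward $\Psi$-orbit form a closed set (compare \cite{ss}). Indeed, they satisfy $|\Psi_tv|\leq c|v|$ for $t\geq0$ with a uniform $c$. Otherwise, normalizing at times where $|\Psi_tv|$ is almost maximal and taking a limit, we would get a nonzero bounded orbit. The same holds for backward orbits.

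The two generators differ by a section $a$ of $\operatorname{End}\nu_X$ supported away from $\Lambda$. Cut $M$ into slabs along the levels $f=s\pm\epsilon$. For small $\epsilon$, an orbit which meets the support of $a$ inside a slab crosses that slab. We remove $a$ from one slab at a time. At intermediate stages the generator may jump along the cuts, but the linear flow stays continuous, which is all we use.

Let $R$ be a slab, with lower boundary $\Sigma$, and identify $\nu_X|_\Sigma$ with $T\Sigma$. For $x\in\Sigma$ let $A(x)$ be $\Psi\circ P^{-1}$ along the orbit segment which crosses $R$ and ends at $x$. If there is no such segment put $A(x)=I$. Then $A$ is smooth, and scaling $a$ shows that it is homotopic to the identity. Let $\mathcal S$ be the set of vectors with bounded forward orbit. Let $\mathcal U$ be the set of $v$ such that $Av$ has bounded backward orbit. These sets are closed and $A\mathcal U\cap\mathcal S=0$.

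Suppose that $r<f(\Sigma)<r+1$, with $r$ an integer. An orbit through $\Sigma$ tends to some $\Lambda_s$ with $s\leq r$. Near $\Lambda_s$ the form (\ref{lyap}) increases to $0$ along any bounded forward orbit, so it is negative there. Thus $\dim\mathcal S_x\leq r$, and likewise $\dim\mathcal U_x\leq m-r-1$.

Take $h$ from Lemma \ref{shear}. Change $X$ in a thin collar of $\Sigma$ in $R$, keeping $Xf<0$, so that the holonomy is composed with $h$. This preserves the homotopy class of $X$. Use the new linear Poincar\'e flow on $R$ and $\Psi$ elsewhere. Since $Dh(\mathcal U)\cap\mathcal S=0$, there is still no nonzero bounded orbit. After the last slab we have $\Psi=P$.
\end{proof}

We must keep track of the homotopy classes of stable bundles. For $2\leq s\leq m-2$, an {\em $s$-structure} over a subset of $M$ is a pair $(Y,F)$, where $Y$ is a nonsingular continuous vector field and $F\subset TM/\R Y$ is a subbundle of rank $s$. A hyperbolic set $\Lambda$ of $X$ {\em realizes} $(Y,F)$ if $(X,E^-)$ and $(Y,F)$ are homotopic $s$-structures over $\Lambda$.

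The space of $s$-structures at a point has the homotopy type of $O(n)/(O(s)\times O(m-s))$. It is connected, and its fundamental group $\Z/2$ is generated by a loop reversing the orientation of $F$. Hence:
\begin{enumerate}
\item[$(*)$] Over a space with the homotopy type of a graph, an $s$-structure is determined up to homotopy by $w_1(F)$, or equivalently by $w_1(\nu_Y/F)$.
\end{enumerate}

The next lemma is a variant of the construction in \cite{dlwy}, with control of the stable planes. Let $\mathcal A$ be the set of diagonal integer $k\times k$ matrices whose diagonal entries have modulus at least $2$.

\begin{lemma}
\label{solenoid}
Let $k\geq1$, $s\geq4$ and $d=k+s$. There are an embedding $\iota:T^k\times\R^s\to\R^d$ and a continuous field $\mathcal E$ of $s$-planes on $\R^d$ with the following properties. Put $V=\iota(T^k\times D^s)$ and $V^+=\iota(T^k\times2D^s)$, with coordinates $(\theta,y)$.
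\begin{enumerate}
\item[(a)] A large ball is obtained from $V^+$ by attaching handles of indices between $2$ and $k+1$.
\item[(b)] On $V^+$ the field $\mathcal E$ is tangent to the discs $\theta=\mathrm{const}$.
\item[(c)] Given finitely many $A_e\in\mathcal A$, there are embeddings $G_e:\R^d\to\R^d$, each preserving or reversing orientation as prescribed, whose images have disjoint compact closures. On $V^+$ they have the form $G_e(\theta,y)=(A_e\theta,G_{e,\theta}(y))$, where $G_{e,\theta}$ is a contraction into the interior of $D^s$. Moreover, $G_e^*\mathcal E$ is homotopic to $\mathcal E$ relative to $V^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
An embedding between products of circles and lines of equal dimension has a Jacobian matrix. Call {\em trivialization} a homotopy class of homotopies, through invertible matrices, from the Jacobian to an unspecified constant. Trivializations can be composed, multiplied by identity maps, and transported along isotopies. We write $g\sim g'$ if two trivialized embeddings are isotopic with matching trivializations.

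An embedding of $\R^d$ has exactly one trivialization. An embedding of $S^1\times\R^j$ has at most one, because $\pi_2(GL_{j+1})=0$. Any two trivialized orientation preserving embeddings $S^1\times\R^4\to\R^5$ are equivalent. Indeed, their cores are isotopic, and the two framings of a circle are distinguished by the class of the Jacobian in $\pi_1(GL_5^+)=\Z/2$.

Write $y=(y',y'',y''')\in\mathbb C\times\mathbb C\times\R^{s-4}$. Take an orientation preserving embedding $c:S^1\times\mathbb C\to\R\times\mathbb C$, framed so that it has a trivialization. Let $c_j$ be $c$ acting on $(\theta_j,y')$, and put $\iota=c_1\circ\cdots\circ c_k$. A ball of dimension at least five is obtained from a tube around a circle by attaching one $2$-handle. Multiplying this decomposition by $T^j$ for $j=k-1,\dots,0$ gives (a).

Up to homotopy, the extensions to $\R^d$ of a map $V^+\to GL_d$ correspond to its homotopies to a constant. So the trivialization of $\iota$ extends the frame $(\partial_\theta,\partial_y)$ from $V^+$ to $\R^d$. Let $\mathcal E$ be spanned by its last $s$ vectors. Then (b) holds.

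For $A=\operatorname{diag}(d_1,\dots,d_k)\in\mathcal A$, let $\psi_j$ act on $(\theta_j,y'')$ by
$$
\psi_j(\theta_j,y'')=\left(d_j\theta_j,\tfrac12e^{i\theta_j}+\rho_j(y'')\right).
$$
Here $\rho_j$ is a contracting embedding of $\mathbb C$ into a tiny disc about $0$, reversing orientation if and only if $d_j<0$. Then $\psi_j$ is an orientation preserving embedding, trivialized through matrices which preserve the $y$-plane. It commutes with $c_i$ for $i\neq j$, since they act on different coordinates. Also $c_j\circ\psi_j\sim c_j$, since these two maps involve only $(\theta_j,y',y'')\in S^1\times\R^4$. Therefore $\iota\circ\psi_j\sim\iota$, and so $\iota\circ\varphi_A\sim\iota$, where
$$
\varphi_A(\theta,y)=\psi_1\circ\cdots\circ\psi_k(\theta,y/10).
$$
By isotopy extension there is a diffeomorphism $h_A$ of $\R^d$ with $h_A\circ\iota=\iota\circ\varphi_A$ on $T^k\times2D^s$, as trivialized embeddings.

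To get $G_e$, first compress $\R^d$ into a bounded ball by an embedding which fixes $V^+$. Then apply $h_{A_e}$. Finally apply $y''\mapsto a_e+\delta y''$ or $y''\mapsto a_e+\delta\overline{y''}$, where the $a_e$ are distinct points near $0$. This last map commutes with $\iota$, and it separates the images when $\delta$ is small. We have $G_e\circ\iota=\iota\circ\varphi_e$ on $T^k\times2D^s$ as trivialized embeddings, where $\varphi_e$ has the required form and is trivialized through matrices preserving the $y$-plane. This says that $G_e^*\mathcal E$ and $\mathcal E$ are homotopic extensions of the same plane field on $V^+$.
\end{proof}

A matrix $A\in\mathcal A$ acts diagonally on the reduced homology of $T^k$, with entries $\lambda(A)_I=\prod_{i\in I}A_{ii}$ indexed by the nonempty sets $I\subset\{1,\dots,k\}$. We regard $\lambda(A)$ as an element of the ring $J=\Z^{2^k-1}$. Let $\mathcal P\subset J$ consist of the nonempty finite sums of elements
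$$
\lambda(A)-\lambda(A'),\qquad A,A'\in\mathcal A,\quad\det A>0>\det A'.
$$

\begin{lemma}
\label{algebra}
The set $\mathcal P$ is closed under sums and products. For any $y_1,y_2\in J$ there is $z\in\mathcal P$ with $z^2+y_1\in\mathcal P$ and $z^2+y_2\in\mathcal P$.
\end{lemma}

\begin{proof}
The first assertion follows from the identity
$$
(\lambda(A)-\lambda(A'))(\lambda(B)-\lambda(B'))=(\lambda(AB)-\lambda(AB'))+(\lambda(A'B')-\lambda(A'B)).
$$
The group $\mathcal P-\mathcal P$ contains $\lambda(A)-\lambda(B)$ for all $A,B\in\mathcal A$. The vectors $(1,\lambda(A))=\bigotimes_i(1,A_{ii})$ span $\Z\oplus J$, because $(1,2)$ and $(1,3)$ span $\Z^2$. So each element of $J$ is an integer combination of the $\lambda(A)$ with coefficients of sum zero. Hence $\mathcal P-\mathcal P=J$.

Write $y_i=p_i-p_i'$ and $1=q-q'$ with all six terms in $\mathcal P$, and let $z$ be the sum of these six terms. Then $z^2+(p_i-p_i')(q-q')$ is a nonempty sum of products of them.
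\end{proof}

We now turn to Morse theory. Our gradient-like fields decrease their Morse function and have the form $(x,-w)$ near each zero. The {\em index} of a zero is the dimension of its unstable manifold. A {\em block} is a compact $n$-manifold $K$ with corners, carrying a vector field which enters transversally through $\partial_+K$ and exits transversally through $\partial_-K$. The rest of the boundary must consist of orbit segments from $\partial_+K$ to $\partial_-K$. We write $\Inv(K)$ for the maximal invariant set. A {\em modification} is a change of the field supported in the interior of $K$.

Let $q$ and $p$ be zeros of indices $b+1$ and $b$. A {\em finger move} pushes the unstable sphere of $q$, along an arc in an intermediate level, through the stable sphere of $p$. It creates two homotopic connecting orbits of opposite signs.

\begin{lemma}
\label{boxes}
Let $K$ be a gradient-like block with zeros $p_1,\dots,p_N$ of index $b$ and $q_1,\dots,q_N$ of index $b+1$, where $1\leq b\leq n-2$, and with transversal invariant manifolds. Suppose that an orbit $\gamma_j$ from $q_j$ to $p_j$ is given for each $j$, and call the other connecting orbits {\em edges}. Put $d=m-b$. After a deformation which creates and destroys no connecting orbit, the following holds.

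There are disjoint boxes $Q_j=[-\tau_0,\tau_0]\times D^b\times D^d$ containing $\overline{\gamma_j}$ in which the field is $(v(\tau),x,-w)$. Here $\tau_0>1$, and $v$ has simple zeros at $\pm1$, is negative between them and is positive elsewhere. The orbit segments leading from a box to a box form disjoint tubes, one for each edge. The tube of an edge $e$ from $q_j$ to $p_l$ joins
$$
(\tau_0,x,w)\in Q_j\quad\mbox{to}\quad(-\tau_0,L_ex,N_ew)\in Q_l,\qquad(x,w)\in D_e\times D^d .
$$
The map $L_e$ is a similarity from a disc $D_e\subset\operatorname{int}D^b$ onto $D^b$, and $N_e$ is a similarity of $D^d$ into its interior.
\end{lemma}

\begin{proof}
By an isotopy of a small unstable sphere of $q_j$, move the edges into the open hemisphere opposite to $\gamma_j$. Do the same on the stable sphere of $p_j$. By Theorem 5.6 of \cite{mi}, the holonomy along a transversal connecting orbit can be deformed, without creating new connections, until its germ is a product of isometries of the unstable and stable coordinates. Doing this along $\gamma_j$ gives a chart around $\overline{\gamma_j}$ in which the field is $(v(\tau),x,-w)$, with $v(\tau)=|\tau|-1$ near $\pm1$. This is the chart used in the proof of Theorem 5.4 of \cite{mi}.

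For small $\epsilon_0$, the edge $e$ passes through a point $(1+\epsilon_0,x_e,0)$ and later through a point $(-1-\epsilon_0,0,w_e)$. We make the germ of its holonomy between these points equal to
$$
(x,w)\mapsto(O_e(x-x_e),\,w_e+O_e'w),
$$
with $O_e,O'_e$ orthogonal. Fix $R$ larger than all $|x_e|$ and $|w_e|$. For large $\mu$ put
$$
\tau_0=1+\epsilon_0/\mu,\qquad Q_j=\{|\tau|\leq\tau_0,\ |x|\leq R/\mu,\ |w|\leq R/\mu\}.
$$
The holonomies from $\tau_0$ to $1+\epsilon_0$ and from $-1-\epsilon_0$ to $-\tau_0$ both equal $(x,w)\mapsto(\mu x,w/\mu)$.

An orbit which leaves $Q_j$ cannot return to it while staying in the chart. As $\mu\to\infty$ the boxes shrink to the arcs $\overline{\gamma_j}$, so by compactness every segment leading from a box to a box follows an edge closely. The formulas above then show that it starts on the face $\tau=\tau_0$ and ends on the face $\tau=-\tau_0$. After rescaling the discs to radius one, they give
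$$
L_ex=\mu^2O_e(x-x_e/R),\qquad N_ew=w_e/R+\mu^{-2}O'_ew .\qedhere
$$
\end{proof}

The following lemma is the central step. It shows that the stable dimension of a hyperbolic set can be chosen independently of the indices of the handles it replaces. We use the $s$-cobordism theorem \cite{k}: {\em an $h$-cobordism of dimension at least six with zero Whitehead torsion is a product, relative to a given product structure on its side.}

\begin{lemma}
\label{blowup}
Let $K$ be a connected gradient-like block with equally many zeros of indices $b$ and $b+1$, and no others, where $1\leq b\leq n-2$. Let $(Y,F)$ be an $s$-structure on $K$ with $4\leq s\leq m-4$ and $s\neq m-b$. Then there is a nonsingular modification for which $\Inv(K)$ is hyperbolic, realizes $(Y,F)$ and has topological dimension at most $n-4$.
\end{lemma}

\begin{proof}
Reversing time replaces $(b,s)$ by $(m-b,m-s)$. So we can assume that $k=m-b-s\geq1$. Put $d=k+s$ and $\pi=\pi_1(K)$.

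\medskip
\noindent{\em Step 1: Choosing the edges.}
Make the invariant manifolds transversal, and take a level $\Sigma$ separating the zeros $p_j$ of index $b$ from the zeros $q_j$ of index $b+1$. It is connected, because $K$ is obtained from $\Sigma\times[0,1]$ by attaching handles of index at least two. Finger moves therefore provide orbits $\gamma_j$ from $q_j$ to $p_j$.

Orient the unstable manifolds so that each $\gamma_j$ has sign $-1$. Choose a lift of each $\overline{\gamma_j}$ to the universal cover, and an orientation of $\nu_Y/F$ along it. An edge $e$ then has an intersection sign $\epsilon_e$, an element $g_e\in\pi$, and a sign $\omega_e$ comparing the orientations of $\nu_Y/F$ along $e$. We shall assign to each edge a matrix $A_e\in\mathcal A$ with
\begin{equation}
\label{sign}
\epsilon_e\,\sgn\det A_e=\omega_e .
\end{equation}
Call $[e]=\sgn(\det A_e)\lambda(A_e)$ the {\em weight} of $e$. Define a square matrix $\Delta$ over $J[\pi]$ by
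\begin{equation}
\label{delta}
\Delta_{lj}=-\delta_{lj}+\sum_{e:\,q_j\to p_l}\epsilon_eg_e\lambda(A_e)=-\delta_{lj}+\sum_{e:\,q_j\to p_l}\omega_eg_e[e].
\end{equation}
We claim that, after adding zeros and edges, $\Delta$ can be reduced by elementary operations to a diagonal matrix with entries $\pm1$.

Begin with any choice satisfying (\ref{sign}). The two edges created by a finger move have the same $g$ and $\omega$ and opposite $\epsilon$. So finger moves along parallel arcs can add edges with any prescribed total weight in $\mathcal P$.

Let $e$ be one of the initial edges, from $q_j$ to $p_l$. In a small flow box around $e\cap\Sigma$, away from the old invariant manifolds, create two cancelling pairs $(p',q')$ and $(p'',q'')$ of indices $(b,b+1)$. Their connecting orbits join the list of the $\gamma$'s. Give them the lifts and orientations transported from $q_j$ along $e$. Inside the flow box, the new spheres do not separate the intermediate level. The stable sphere of $p_l$ separates it only if $b=1$, and in that case we work on one side of it. So we can make finger moves in the flow box along arcs which cross no other sphere. The resulting edges have $(g,\omega)=(g_e,\omega_e)$ if they end at $p_l$, and $(g,\omega)=(1,1)$ otherwise.

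By Lemma \ref{algebra} there is $z\in\mathcal P$ with $z^2+2\in\mathcal P$ and $z^2-[e]\in\mathcal P$. Add edges with the following total weights:
$$
\begin{array}{c|ccc}
 & \mbox{from }q_j & \mbox{from }q' & \mbox{from }q''\\ \hline
\mbox{to }p_l & z^2+z^4-[e] & z & \mbox{none}\\
\mbox{to }p' & z & 2+z^2 & 2z+z^3\\
\mbox{to }p'' & \mbox{none} & z & 2+z^2
\end{array}
$$
The diagonal block of $\Delta$ belonging to the new zeros is
$$
E=\begin{pmatrix}1+z^2&2z+z^3\\ z&1+z^2\end{pmatrix}
=\begin{pmatrix}1&z\\0&1\end{pmatrix}\begin{pmatrix}1&0\\z&1\end{pmatrix}\begin{pmatrix}1&z\\0&1\end{pmatrix},
$$
and $(E^{-1})_{11}=1+z^2$. Use $E$ to clear the rest of its rows and columns. The contribution of $e$ and the new edges to the entry $(l,j)$ becomes
$$
\omega_eg_e\left([e]+(z^2+z^4-[e])-z(1+z^2)z\right)=0.
$$
Doing this for each initial edge reduces $\Delta$ to a direct sum of $-I$ and blocks of the form $E$. This proves the claim.

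\medskip
\noindent{\em Step 2: Inserting tori.}
Apply Lemma \ref{boxes}, with $x$ positively oriented on the unstable manifold of $p_j$. The orbit $\gamma_j$ and the edges leave $q_j$ in opposite $\tau$-directions, so $\epsilon_e=\sgn\det L_e$. Take $G_e$ from Lemma \ref{solenoid}, with the same effect on orientation as $N_e$. Identify $D^d$ with a ball containing $V^+$ and the images of the $G_e$ well inside its interior.

By Lemma \ref{solenoid}(a) there is a field $\eta$ on $D^d$ which equals $-w$ near the boundary and $(0,-y)$ on $V^+$, and which is gradient-like and Morse--Smale outside $V^+$, with zeros $c$ of indices between $2$ and $k+1$. Perturb $G_e$ outside $V^+$ so that each $G_e(W^u(c))$ is transversal to each $W^s(c')$.

Take slightly smaller boxes $\{|\tau|\leq\tau_1,\ |x|\leq r\}$, with $\tau_1>1$ and all $D_e$ inside $\{|x|<r\}$. Change only the $w$-component of the field in $Q_j$, independently of $x$ for $|x|\leq r$, so that it equals $\eta$ in the smaller box. On the stretch $-\tau_0<\tau<-\tau_1$ we can also insert any compactly supported isotopy of $\operatorname{int}D^d$. Two families of disjointly embedded discs with the same orientations are ambient isotopic, so we can prescribe the $w$-parts of the transitions.

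We keep the old notation for the smaller boxes. The field in $Q_j$ is now $(v(\tau),x,\eta(w))$, and the transition along the tube of $e$ is $L_e\times G_e$. The zeros are two tori in each box, together with the points $(p_j,c)$ and $(q_j,c)$. There is no other recurrence, because an orbit arriving through a tube stays in $\tau<-1$ and cannot enter another tube.

\medskip
\noindent{\em Step 3: Removing the isolated zeros.}
Let $Z$ be the part of the boxes where $w\in V^+$. No forward orbit from $Z$ converges to an isolated zero, since $V^+$ is forward invariant under $\eta$ and $G_e(V^+)\subset V$. The stable manifolds of the isolated zeros thus form a compact set disjoint from $Z$. A thin neighborhood of its union with $\partial_+K$, with transversal lower boundary, is a block $K_2$ disjoint from $Z$. Let $K_1$ be the complementary block.

The field on $K_2$ is gradient-like \cite{sm}. Its indices lie between $b+2\geq3$ and $b+k+2\leq n-3$. So both $\partial_\pm K_2$ have the same fundamental group as $K_2$. This group is $\pi_1(\partial_+K)=\pi$, since $b+1\leq n-3$.

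Let $C_*$ be the Morse complex of $\eta$, which computes $H_*(D^d,V^+)$. Besides the connections given by $\eta$, the isolated zeros are joined by the orbits $\gamma_j\times\{c\}$, and by the orbits in the tube of $e$ corresponding to $G_e(W^u(c))\cap W^s(c')$. Hence the Morse complex of $K_2$ over $\Z[\pi]$ is the mapping cone of the endomorphism of $\bigoplus_j\Z[\pi]\otimes C_*$ with entries
$$
-\delta_{lj}+\sum_{e:\,q_j\to p_l}\epsilon_eg_e\,(G_e)_\# .
$$
The groups $H_{i+1}(D^d,V^+)=\widetilde H_i(T^k)$ are free, and $G_e$ acts on them by $\lambda(A_e)$. After an integral change of basis, $C_*$ is the direct sum of its homology and of elementary acyclic complexes. So the cone is simply equivalent to the cone of the induced map on homology, which is (\ref{delta}). By Step 1 it is acyclic with zero Whitehead torsion. Thus $K_2$ is a product, and we modify the field there so that every orbit crosses $K_2$.

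\medskip
\noindent{\em Step 4: The hyperbolic set.}
Choose $r<1$ with all $D_e\subset\{|x|<r\}$. In the interior of $Z$, change the $\tau$-component of the field so that it is a positive function of $\tau$ alone on $\{|x|\leq r,\ w\in V\}$. No zeros remain. Put $\Lambda=\Inv(K)=\Inv(K_1)$.

No half-orbit of $\Lambda$ stays in a single box. Along such a half-orbit $x$ would tend to $0$, and $w$ would tend to the core torus of $V$ or to some $c$. In the first case $\tau$ would eventually move with speed bounded away from zero, and in the second the orbit would enter $K_2$. No half-orbit of $\Lambda$ avoids the boxes either. So every orbit of $\Lambda$ runs through a bi-infinite sequence of boxes and tubes. To cross a box from $-\tau_0$ to $\tau_0$ it must meet $Z$, and then it has $w\in V$ throughout the next box. Also $|x|<r$, since it exits through a tube.

The return map to the faces $\tau=\tau_0$ therefore has, near $\Lambda$, the form
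$$
(x,\theta,y)\mapsto\left(\mu L_ex,\ A_e\theta,\ \mu^{-1}G_{e,\theta}(y)\right),\qquad\mu>1.
$$
Its derivative preserves and contracts the $y$-plane, and expands the quotient. Hence $\Lambda$ is hyperbolic with $E^-=\mathcal E$. It is locally the product of $\R^{k+1}$ and a zero-dimensional set, and $k+1\leq n-4$.

It remains to compare the $s$-structures. The union of the boxes and tubes has the homotopy type of a graph. In the boxes consider $(\partial_\tau,\mathcal E)$. Extend it over the tube of $e$ using the direction of the tube and the homotopy in Lemma \ref{solenoid}(c). This homotopy is relative to $V^+$, so over $\Lambda$ we obtain a structure homotopic to $(X,E^-)$. In each box, orient the quotient bundle by $(x,\theta)$. The tube of $e$ multiplies this orientation by $\epsilon_e\sgn\det A_e$, which is $\omega_e$ by (\ref{sign}). By $(*)$, the set $\Lambda$ realizes $(Y,F)$.
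\end{proof}

We need the excluded case $s=m-b$ only for a single round handle. As in \cite{as}, round handles also let us adjust the homotopy class of a field. We use the following classification \cite{ko}. {\em Two nonsingular fields on a compact connected manifold $C$ of dimension at least four, equal near $\partial C$, are homotopic relative to $\partial C$ if and only if their difference class vanishes.} This class is the stably framed bordism class of the zero set of a generic homotopy between them. It is additive, and lies in $\Omega_1^{fr}(C)=H_1(C;\Z)\oplus\Z/2$.

\begin{lemma}
\label{round}
Let $K$ be a connected gradient-like block with exactly two zeros, of indices $b$ and $b+1$, joined by no orbit, where $4\leq b\leq m-4$. There are nonsingular modifications for which $\Inv(K)$ is a hyperbolic periodic orbit realizing every $(m-b)$-structure on $K$.

Suppose also that $K$ lies in a compact connected $n$-manifold $C$, that $H_1(K)\to H_1(C)$ is onto, and that the field extends to $C$ without further zeros. Then these modifications represent all homotopy classes, relative to $\partial C$, of nonsingular fields with the given boundary values.
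\end{lemma}

\begin{proof}
Any homotopy class $\alpha$ of paths between the two zeros can be used for a finger move. The two resulting connections close up to a circle which is contractible in $K$. Make them antipodal at both zeros and normalize their holonomies as in Lemma \ref{boxes}. Their signs are opposite and the circle preserves orientation, so it has a neighborhood $S^1\times D^b\times D^{m-b}$ in which the field is $(v(\theta),x,-w)$.

Take $R>\max|v|$ and a bump function $\beta(x,w)$ with small support, equal to $1$ near $0$. Put
$$
X_\alpha^t=(v(\theta)+tR\beta(x,w),\,x,\,-w),\qquad-1\leq t\leq1.
$$
The circle is the maximal invariant set of the gradient-like field $X_\alpha^0$. So orbits which leave the neighborhood after meeting the small support of $\beta$ never return to that support. Hence for $t=\pm1$ the set $\Inv(K)$ is the circle, which is now a hyperbolic periodic orbit. It is contractible and $E^-$ is orientable, so $(*)$ proves the first assertion.

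The homotopy from $X_\alpha^1$ back to the original field has as zero set an arc in the class $\alpha$. So the difference class of $X_\alpha^1$ and $X_{\alpha'}^1$ projects to $\pm(\alpha-\alpha')\in H_1(C)$, which can be any element.

The family $X^t_\alpha$ has as zero set one contractible circle. Near it the family can be deformed to $(t,x,-w)$. The derivative of this map is constant in the coordinates $(\theta,t,x,w)$, so the circle carries the translation invariant framing, which generates $\Z/2$. Thus the fields $X_\alpha^{\pm1}$ exhaust all difference classes.
\end{proof}

Our last lemma produces the Morse function. Let $\nu$ be a Euclidean bundle of rank $m$ over a manifold $C$, and let $H$ be a smooth field of symmetric operators on $\nu$, with eigenvalues $\mu_1\leq\dots\leq\mu_m$. On the open set
$$
O_s=\{\mu_s<\mu_{s+1}\}
$$
the first $s$ eigenvalues define a smooth subbundle $F_s\subset\nu$.

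The symmetric matrices whose distinct eigenvalues have multiplicities $r_1,\dots,r_l$, in increasing order of the eigenvalues, form a submanifold of codimension $\sum\kappa(r_j)$ \cite{nw}, where
\begin{equation}
\label{kappa}
\kappa(r)=\tfrac12r(r+1)-1\geq2(r-1).
\end{equation}
Call $H$ {\em generic} if it is transversal to all these submanifolds. Their preimages are then submanifolds of $C$, called {\em strata}. Near a point $p$ with multiplicities $r_1,\dots,r_l$ there is an orthonormal frame in which
$$
H=\bigoplus_j\,(\bar\mu_jI+y_j),
$$
where $y_j$ is a traceless symmetric $r_j\times r_j$ matrix and the blocks have disjoint spectra. By transversality, the $y_j$ are part of a coordinate system $(z,y_1,\dots,y_l)$ centered at $p$. The stratum of $p$ is $\{y=0\}$.

Call a vector field $\xi$ {\em adapted} if there is a metric covariant derivative $D$ along $\xi$ such that, at every point, $DH$ acts as a scalar on each eigenspace of $H$. Such a field is tangent to all strata, so its flow preserves them. Moreover, the eigenspaces are $D$-parallel along its orbits. The pairs $(\xi,D)$ form a module over $C^\infty(C)$. The fields $\partial/\partial z_i$ and the radial fields in the variables $y_j$ are adapted, with $D$ the derivative in the frame above. Consequently, adapted fields span the tangent space of each stratum at each of its points. Where the spectrum is simple, every field is adapted.

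\begin{lemma}
\label{morse}
Let $C$ be a connected $n$-dimensional cobordism between nonempty manifolds $\partial_+C$ and $\partial_-C$. Let $H$ be generic, with simple spectrum on $\partial C$. Let $\sigma:\{0,\dots,n\}\to\{1,\dots,m-1\}$ be nondecreasing, with $\sigma(i+2)>\sigma(i)$ for all $i\leq n-2$. Then there is an adapted gradient-like field $\xi$, equal near $\partial C$ to any given field entering through $\partial_+C$ and exiting through $\partial_-C$, such that:
\begin{enumerate}
\item[(a)] every zero $p$ lies in $O_{\sigma(\ind p)}$;
\item[(b)] if an orbit runs from $p$ to $q$, then $\sigma(\ind p)\geq\sigma(\ind q)$;
\item[(c)] some orbit along which the spectrum is simple runs from $\partial_+C$ to $\partial_-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first describe the local models. Let $p$ have multiplicities $r_1,\dots,r_l$, and let $i$ be an integer between $0$ and the dimension of its stratum. Put
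$$
a_j=r_1+\dots+r_j,\qquad i_j=i+\kappa(r_1)+\dots+\kappa(r_j),\qquad0\leq j\leq l.
$$
We have $\sigma(i_0)>a_0=0$ and $\sigma(i_l)<a_l=m$. Let $h$ be the least integer with $\sigma(i_h)\leq a_h$. By (\ref{kappa}) and the hypothesis on $\sigma$,
$$
\sigma(i_h)\geq\sigma(i_{h-1})+r_h-1\geq a_h .
$$
Therefore
\begin{equation}
\label{rule}
\sigma(i_h)=a_h,\qquad\sigma(i_j)>a_j\quad\mbox{for }j<h.
\end{equation}
Write $z=(z_-,z_+)$ with $z_-\in\R^i$. The {\em model} at $p$ is the function
$$
\mathrm{const}-|z_-|^2+|z_+|^2-\sum_{j\leq h}|y_j|^2+\sum_{j>h}|y_j|^2 .
$$
Its standard linear gradient-like field is adapted. Its index is $i_h$, so it satisfies (a).

Call a point {\em critical} for a function $f$ if it is critical for the restriction of $f$ to its stratum. This means that $\xi f$ vanishes there for every adapted $\xi$. So the critical set is closed, and $p$ is the only critical point of its model.

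Choose an arc from $\partial_+C$ to $\partial_-C$ along which the spectrum is simple. This is possible because the other strata have codimension at least two. Start with a function $f$ which has the required behavior near $\partial C$ and has negative derivative along the arc. Treat the strata in order of decreasing codimension. When we reach a stratum $S$, the critical points on $\overline S\setminus S$ already have model form, so those on $S$ form a compact set. Perturb $f$ to make them nondegenerate on $S$. Then, without changing $f|_S$, give $f$ the model form near each of them, taking $i$ to be its index on $S$.

A partition of unity now gives an adapted gradient-like field $\xi$ for $f$, equal to the model field near each zero and tangent to the arc. It satisfies (a) and (c), and these persist under small perturbations away from the zeros and from $\partial C$. Adapted fields with small support span the tangent spaces of the strata. So parametric transversality on compact pieces, and Baire's theorem in the space of pairs $(\xi,D)$, allow us to assume that $W^u(p)\cap S$ and $W^s(q)\cap S$ are transversal in $S$ for all $p$, $q$ and $S$.

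To prove (b), suppose that an orbit in $S$ runs from $p$ to $q$ and that $a=\sigma(\ind p)<\sigma(\ind q)$. Let $i,a_j,i_j,h$ now refer to the model at $q$. The local stable manifold of $q$ is $\{z_-=0,\ y_1=\dots=y_h=0\}$. It meets $S$, so the first $h$ multiplicities of $S$ are those of $q$, and $W^s(q)\cap S$ has codimension $i$ in $S$.

Since $p\in O_a\cap\overline S$, we have $S\subset O_a$. As $a<a_h$, it follows that $a=a_j$ for some $j<h$. On the local unstable manifold of $p$, the matrix coordinates belonging to the first $a$ eigenvalues are free and the others vanish. So $W^u(p)\cap S$ has dimension $\ind p-\kappa(r_1)-\dots-\kappa(r_j)$. By transversality this number is at least $i$, that is, $\ind p\geq i_j$. Then (\ref{rule}) gives $a=\sigma(\ind p)\geq\sigma(i_j)>a_j=a$, a contradiction.
\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
We construct a field in the given homotopy class to which Lemma \ref{formal} applies.

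\medskip
\noindent{\em Step 1: An attractor and a repeller.}
Apply Lemma \ref{solenoid} with $s=4$, $k=m-4$ and the single matrix $2I$, to get an orientation preserving embedding $G$. On a large ball, $G$ agrees with a compactly supported diffeomorphism of $\R^m$ which is isotopic to the identity. Its suspension is a nonsingular field on $S^1\times\R^m$. The suspension $\Lambda_4$ of $\bigcap_jG^j(V)$ is a hyperbolic attractor, of stable dimension $4$ and topological dimension $n-4$. Let $K_4$ be a compact trapping neighborhood of $\Lambda_4$ in its basin, with smooth transversal boundary. This boundary is the orbit space of the basin minus $\Lambda_4$, so it is connected because $V\setminus G(V)$ is.

Take two disjoint copies of $S^1\times D^m$ in $M$. As $S^{n-1}$ is simply connected, the given field is homotopic to a field $X_0$ which equals this model on the first copy and its time reversal on the second. The second copy contains a repeller $\Lambda_{m-4}$ with neighborhood $K_{m-4}$. The closure $C$ of $M\setminus(K_4\cup K_{m-4})$ is a connected cobordism with $\partial_-C=\partial K_4$.

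Put $\nu=\nu_{X_0}$. Choose a metric and a generic $H$ on $\nu$ which are constant on the two solid tori, where $H$ has simple spectrum. By Lemma \ref{solenoid}(c), the stable bundle of $\Lambda_4$ extends to an orientable plane field on its solid torus. So $\Lambda_4$ realizes $(X_0,F_4)$ by $(*)$. Likewise $\Lambda_{m-4}$ realizes $(X_0,F_{m-4})$.

\medskip
\noindent{\em Step 2: Labels.}
Divide $\{0,\dots,n\}$ into the consecutive groups
$$
I_0=\{0,1\},\quad I_1=\{2,3\},\quad\dots,\quad I_T=\{n-1,n\},\qquad T=\lfloor n/2\rfloor,
$$
where $\{n-2\}$ forms a group by itself if $n$ is even. Put $b_0=1$, $b_T=n-2$, $b_t=n-3$ for the one-element group, and $b_t=2t$ otherwise. The sequence $b_t$ is increasing. Let $t_*$ be the least $t$ with $b_t+t+6\geq m$, so that $1\leq t_*\leq T$. Define
$$
s_t=t+6\quad(t<t_*),\qquad s_*=t_*+6,\qquad s_t=t+7\quad(t\geq t_*).
$$
These numbers are distinct, $s_0<s_*<s_T$, and $s_t\neq m-b_t$ for all $t$. The hypothesis $n\geq25$ is used here: it says precisely that
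$$
s_T=\lfloor n/2\rfloor+7<m-4 .
$$
Apply Lemma \ref{morse} with $\sigma=s_t$ on $I_t$, to get a field $\xi$ equal to $X_0$ near $\partial C$. Give each zero $p$ the {\em label} $\sigma(\ind p)$.

\medskip
\noindent{\em Step 3: Balancing the zeros.}
Let $c_i$ be the number of zeros of index $i$. Since $C$ is connected, $c_1\geq c_0$ and $c_{n-1}\geq c_n$. In Step 4 we cancel the zeros of indices $0$ and $n$ against zeros of indices $1$ and $n-1$. After that, we want label $s_t$ to have equally many zeros of indices $b_t$ and $b_t+1$. This requires some additional zeros, all with indices in $[2,n-2]$. Count them by a polynomial $a(u)$, whose coefficient of $u^i$ is the number required in index $i$.

Since $X_0$ is nonsingular, $\sum(-1)^ic_i=0$, and so $a(-1)=0$. Hence
$$
a(u)=(1+u)\left(a^+(u)-a^-(u)\right),
$$
where $a^\pm$ have nonnegative integer coefficients and involve only degrees in $[2,n-3]$. Adding $u^{m-s_*}$ to both, we can assume that this monomial occurs in $a^-$.

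Near the orbit given by Lemma \ref{morse}(c), take disjoint flow tubes from $\partial_+C$ to $\partial_-C$, and create one cancelling pair of zeros in each. Choose the indices so that the upper zeros of these pairs are counted by
$$
(1+u)a^+(u)=a(u)+(1+u)a^-(u).
$$
The field, still denoted by $\xi$, remains adapted and gradient-like. Give the upper zeros counted by $a(u)$ the labels $s_t$ for which they were required. Give the other upper zeros the label $s_*$, and all the lower zeros the label $5$. The lower zeros are counted by $(1+u)a^+(u)/u$. Thus the zeros of label $5$, and also those of label $s_*$, can be arranged in pairs of consecutive indices. No orbit joins two zeros of label $5$, or two of label $s_*$. One pair of label $s_*$ has indices $m-s_*$ and $m-s_*+1$; call it {\em special}.

Labels do not increase along connecting orbits. By the rearrangement theorem (\cite{mi}, Theorem 4.1), which does not change the field, hypersurfaces transversal to $\xi$ cut $C$ into cobordisms $C_s$, where $C_s$ contains exactly the zeros of label $s$. The flow passes through them in decreasing order of $s$.

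Zeros of index at most $1$ have label at most $s_0$, and zeros of index at least $n-1$ have label $s_T$. So $C$ is obtained from any $C_{s_t}$, and also from a collar of $\partial_-C_{s_*}$, by attaching handles of index at least two on either side. Hence these manifolds are connected, and $\pi_1(\partial_-C_{s_*})\to\pi_1(C)$ is onto.

\medskip
\noindent{\em Step 4: The hyperbolic pieces.}
The zeros of $C_s$ lie in $O_s$. Since $\xi$ is adapted, the compact set $C_s\setminus O_s$ is a union of orbit segments crossing $C_s$. It has codimension at least two.

For $s=s_t$, remove the orbits through a thin neighborhood of $\partial_-C_s\setminus O_s$. One component of what remains is a connected block $K_s\subset O_s$ which contains all the zeros of $C_s$ and meets both $\partial_\pm C_s$. In $K_{s_0}$ and $K_{s_T}$ cancel the zeros of indices $0$ and $n$ (\cite{mi}, Theorem 8.1). Then apply Lemma \ref{blowup} to each $K_{s_t}$, with the structure $(X_0,F_{s_t})$.

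For $s=5$ or $s=s_*$, the unstable spheres of the zeros have codimension at least two in the connected manifold $\partial_-C_s$. They lie in the invariant open set where the spectrum is simple. Join them in pairs by disjoint arcs within that set. To the arc of the special pair add loops, within the same set, which generate $\pi_1(\partial_-C_{s_*})$. The orbits through disjoint neighborhoods of these configurations, together with the zeros and their stable discs, form disjoint connected blocks with two zeros each. Let $K_s\subset O_s$ be their union. To a block with indices $b$ and $b+1$ apply Lemma \ref{blowup} with $(X_0,F_s)$ if $s\neq m-b$, and Lemma \ref{round} otherwise. Treat the special block last.

We obtain a nonsingular field $X$ on $M$, equal to $X_0$ on $K_4\cup K_{m-4}$ and to $\xi$ outside the sets $K_s$. By the second part of Lemma \ref{round}, we can choose it homotopic to $X_0$. Each $\Lambda_s=\Inv(K_s)$ is hyperbolic, realizes $(X_0,F_s)$ and has dimension at most $n-4$. The cutting hypersurfaces give a filtration of $M$ whose successive maximal invariant sets are the $\Lambda_s$. So there is a smooth Lyapunov function $f$ with $f=s$ on $\Lambda_s$ and $Xf<0$ elsewhere \cite{ns}.

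\medskip
\noindent{\em Step 5: The auxiliary linear flow.}
A homotopy from $X$ to $X_0$ identifies $\nu_X$ with $\nu$. Over $\Lambda_s$ any two such homotopies are homotopic with fixed ends, because $\dim\Lambda_s\leq n-4$ and $S^{n-1}$ is $(n-2)$-connected. Therefore $E^-$ is homotopic to $F_s$ as a subbundle of $\nu|_{\Lambda_s}$.

Over $O_s$ define
$$
B_s(v)=|v|^2-2|\Pi_sv|^2,
$$
where $\Pi_s$ is the orthogonal projection onto $F_s$. Since the $F_s$ are nested,
\begin{equation}
\label{nested}
B_r\geq B_s\quad\mbox{on }O_r\cap O_s\mbox{ whenever }r\leq s.
\end{equation}
Near $\Lambda_s$, the form $B_s$ is homotopic to the form (\ref{lyap}) through nondegenerate forms, since their negative subbundles are homotopic. So, changing the identification $\nu_X\cong\nu$ by an automorphism supported in the interior of $K_s$, we can assume that the two forms agree near $\Lambda_s$.

Let $D$ be the covariant derivative associated with $\xi$. Outside the sets $K_s$, let $\Psi$ be $D$-parallel transport. It preserves every $B_r$ wherever that form is defined. Inside $K_s$, use a partition of unity to combine three generators: that of $P$ near $\Lambda_s$, the derivative $D$ near $\partial K_s$, and elsewhere a metric covariant derivative along $X$ preserving $F_s$. None of them decreases $B_s$. So $B_s$ is nondecreasing along $\Psi$ in $K_s$, and its derivative is positive definite near $\Lambda_s$.

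Take $v\neq0$ over a point $x$. Let $s(t)$ be the label of the last set $K_s$ visited by the orbit of $x$ up to time $t$. Between these sets the orbit stays in one stratum, so $\phi_t(x)\in O_{s(t)}$, and we can put
$$
q(t)=B_{s(t)}(\Psi_tv).
$$
The label $s(t)$ is nonincreasing, so $q$ is nondecreasing by (\ref{nested}). Moreover, $q'(t)\geq c|\Psi_tv|^2$ for some $c>0$ and all large $|t|$.

If $\Psi_tv$ were bounded, then $q$ would be bounded and $|\Psi_tv|^2$ would be integrable at both ends. The monotone function $q$ would then tend to $0$ at both ends, and so vanish identically. This contradicts $q'(t)>0$ for large $t$. Thus $\Psi$ has no nonzero bounded orbit, and Lemma \ref{formal} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
If $\chi(M)=0$, then $M$ has a nonsingular vector field by Hopf's theorem. So (B1) implies (B2) by Theorem \ref{main} and Lemma \ref{robust}. Obviously (B2) implies (B3). For an expansive flow and small $\delta$, each $\Gamma_\delta(x)$ lies in one orbit, so (B3) implies (B4) (this is Theorem 2.2(A5) of \cite{cm}).

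Now let $\phi$ be measure-expansive. We claim that every open ball carries a probability measure giving zero mass to each orbit. If the ball consists of singularities, any non-atomic probability will do. Otherwise it contains a compact local cross-section through a regular point. This section is uncountable, because countably many arcs cannot fill an open subset of $M$, and it meets each orbit in a countable set. A non-atomic probability on it proves the claim.

Suppose that $\phi$ has a singularity $p$. Take such a probability $\mu_j$ in the ball $B(p,1/j)$, and put $\mu=\sum_j2^{-j}\mu_j$. This measure gives zero mass to each orbit. As in Lemma 3.2 of \cite{cm}, the choice $h\equiv0$ shows that $B(p,\delta)\subset\Gamma_\delta(p)$ for every $\delta>0$. So $\mu$ is not expansive, a contradiction.

Hence $\phi$ has no singularities. By compactness, $\phi_t$ has no fixed points for small $t>0$. It is homotopic to the identity, so the Lefschetz theorem gives $\chi(M)=0$.
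\end{proof}

\end{document}
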